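\documentclass[12pt,centertags,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ddc}{dd^c}
\newcommand{\dc}{d^c}
\newcommand{\tr}{\mathop{\mathrm{tr}}\nolimits}
\newcommand{\dist}{\mathop{\mathrm{dist}}\nolimits}
\newcommand{\Lip}{\mathop{\mathrm{Lip}}\nolimits}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mU}{\mathcal{U}}
\newcommand{\mJ}{\mathcal{J}}

\title[Domination and intersection of positive closed currents]{Domination and intersection of positive closed currents of arbitrary bi-degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

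\begin{abstract}
We show that, outside a pluripolar set, every positive closed $(p,p)$-current on a compact K\"ahler manifold is bounded by the $p$-th power of a positive closed $(1,1)$-current of controlled mass. We use this to construct a non-pluripolar product for positive closed currents of all bi-degrees, with no hypothesis on their regularity or relative position. The product is positive, closed, commutative, associative and bi-meromorphically invariant. We also prove that a current has a H\"older continuous super-potential exactly when the dominating $(1,1)$-current can be chosen with H\"older continuous potentials.
\end{abstract}

\maketitle

\noindent
{\bf Classification AMS 2020}: 32U40, 32W20, 32Q15.

\section{Introduction}

Any finite family of positive closed $(1,1)$-currents on a compact K\"ahler manifold can be multiplied. One truncates the potentials, applies the theory of Bedford and Taylor \cite{BT82,BT87} and discards the set where the potentials are infinite. The result is the non-pluripolar product of Boucksom, Eyssidieux, Guedj and Zeriahi \cite{BEGZ}. Vu \cite{Vu} extended it to the case where one factor has higher bi-degree. When two factors have higher bi-degree, there is no potential to truncate.

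The problem of intersecting such currents was raised by Demailly \cite{Demailly92}. Dinh and Sibony approached it with super-potentials \cite{DS09,DS10} and with densities \cite{DS18}. Dinh, Nguy\^en and Vu \cite{DNV} showed that the two approaches give the same product if one factor has a continuous super-potential. Further sufficient conditions for the existence of the product are due to Nguy\^en \cite{Nguyen} and Ahn \cite{Ahn}. All these results put a regularity or integrability hypothesis on the currents. Our aim is to obtain a product without any such hypothesis. It comes from a structure theorem which ties every positive closed current to a single quasi-plurisubharmonic function.

Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $k$. If $u$ is an $\omega$-plurisubharmonic ($\omega$-p.s.h.) function, its non-pluripolar powers are the increasing limits
$$\big\langle(\omega+\ddc u)^p\big\rangle:=\lim_{j\to\infty}\one_{\{u>-j\}}\big(\omega+\ddc\max(u,-j)\big)^p .$$
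They are positive and closed, have mass at most $\int\omega^k$ and have no mass on pluripolar sets. On $\{u>-j\}$, the limit equals the $j$-th term. Here is our first main result.

\begin{theorem}\label{t:main_1}
There is a constant $c>0$, depending only on $(X,\omega)$, with the following property. For every positive closed $(p,p)$-current $T$ on $X$, with $1\leq p\leq k$, there is an $\omega$-p.s.h. function $u$ such that
$$T\leq c\,\|T\|\,\big\langle(\omega+\ddc u)^p\big\rangle\quad\text{on}\quad\{u>-\infty\}.$$
In particular, $T$ has no mass on pluripolar sets if and only if it is bounded by the $p$-th non-pluripolar power of a positive closed $(1,1)$-current.
\end{theorem}

For $p=1$, one can take a multiple of a quasi-potential of $T$. For $p=k$, the statement follows from the solution of the Monge-Amp\`ere equation by Guedj and Zeriahi \cite{GZ07}. We know of no earlier result of this kind for singular currents with $1<p<k$. There is an algebraic analogue: an irreducible projective variety is a component of a complete intersection of comparable degree, see Chardin-Philippon \cite{CP} and Walsh \cite{Walsh}.

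Before stating the second result, we recall the two earlier products, following \cite{DS10,DNV}. If $R$ is a difference of positive closed currents $R^\pm$, let $\|R\|_*$ be the least value of $\|R^+\|+\|R^-\|$. Let $\|R\|_{-2}$ be its norm as a functional on $\mathcal C^2$ forms. Fix a smooth closed form $\theta$ cohomologous to $T$. The {\it super-potential} of $T$ is given by
$$\mU_T(\ddc\Psi):=\langle T-\theta,\Psi\rangle$$
for smooth real $(k-p,k-p)$-forms $\Psi$. It is {\it continuous} if it extends to exact currents of finite $*$-norm, continuously along $*$-bounded weakly convergent sequences. It is {\it H\"older continuous} if, in addition, $|\mU_T(R)|\leq c\|R\|_{-2}^\beta$ for $\|R\|_*\leq1$ and some constants $c,\beta>0$. When $\mU_T$ is continuous and $S$ is positive closed, $T\wedge S$ is defined by
\begin{equation}\label{e:sp-wedge}
\langle T\wedge S,\phi\rangle:=\langle\theta\wedge S,\phi\rangle+\mU_T(\ddc\phi\wedge S).
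\end{equation}
The product given by densities is denoted by $T\curlywedge S$. We only need to know that, when it is well-defined, it is the limit in every chart of $T\wedge(S*\rho_\epsilon)$, where $\rho_\epsilon$ is a standard radial smoothing kernel. This follows from the local description of tangent currents in \cite[Section 3]{DNV}.

Call a function {\it tame} if it is locally a difference of bounded p.s.h. functions. A {\it cut-off} for $T$ on an open set is a function $\chi=\xi^3$ such that $\xi$ is tame, $0\leq\xi\leq1$, and locally
$$\xi T\leq(\ddc v)^p\quad\text{for some bounded p.s.h. function } v.$$
The cube is a technical convenience. By Theorem \ref{t:main_1}, every $T$ has cut-offs which increase to $1$ outside a pluripolar set. They replace the truncation of potentials.

\begin{theorem}\label{t:main_2}
Let $T$ and $S$ be positive closed currents on $X$ of bi-degrees $(p,p)$ and $(q,q)$, with $p,q\geq1$ and $p+q\leq k$. There is a unique positive current $\langle T\wedge S\rangle$, with no mass on pluripolar sets, such that in every chart and for all cut-offs $\chi$ for $T$ and $\chi'$ for $S$
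$$\chi\chi'\,\langle T\wedge S\rangle=\lim_{\epsilon,\epsilon'\to0}\big((\chi T)*\rho_\epsilon\big)\wedge\big((\chi'S)*\rho_{\epsilon'}\big).$$
It is closed, its mass is at most $c\|T\|\|S\|$ with $c=c(X,\omega)$, and the following properties hold.
\begin{itemize}
\item[(1)] The product is bi-additive, commutative and associative. It commutes with the pull-back by dominant meromorphic maps between compact K\"ahler manifolds.
\item[(2)] If $T_n\to T$ and $S_n\to S$ weakly, and each sequence is bounded from above by a fixed positive closed current, then $\langle T_n\wedge S_n\rangle\to\langle T\wedge S\rangle$.
\item[(3)] On $(1,1)$-currents, the product and its iterates are those of \cite{BEGZ}.
\item[(4)] If $T\curlywedge S$ is well-defined, then $\langle T\wedge S\rangle\leq T\curlywedge S$. If $T$ has a continuous super-potential and $S$ has no mass on pluripolar sets, then $\langle T\wedge S\rangle=T\wedge S=T\curlywedge S$.
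\end{itemize}
\end{theorem}

In (1), a current is pulled back on a Zariski open set where the map is a holomorphic submersion, and then extended by $0$. So the positive closed currents with no mass on pluripolar sets span a commutative graded algebra which is a bi-meromorphic invariant of $X$. As in bi-degree $(1,1)$, the product ignores what is carried by pluripolar sets, and its class need not be the cup-product of the classes.

Our last result describes the currents which arise most often in dynamics. The domination principle of \cite[Th.~1.1]{DNV} states that if $T\leq T'$ are positive closed and $T'$ has a H\"older continuous super-potential, then so does $T$. We show that this principle, applied to powers of $(1,1)$-currents, produces all currents with that property.

\begin{theorem}\label{t:main_3}
Let $T$ be a positive closed $(p,p)$-current on $X$, with $1\leq p\leq k$. The following properties are equivalent.
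\begin{itemize}
\item[(1)] $T$ has a H\"older continuous super-potential.
\item[(2)] $T\leq c\,(\omega+\ddc u)^p$ for a constant $c$ and a H\"older continuous $\omega$-p.s.h. function $u$.
\item[(3)] Locally, $T\leq(\ddc v)^p$ for a H\"older continuous p.s.h. function $v$.
\end{itemize}
\end{theorem}

The case of measures follows from the work of Dinh and Nguy\^en \cite{DN14}. The theorem applies, for instance, to the Green currents of automorphisms of $X$, whose super-potentials are H\"older continuous \cite{DS10}.

The paper is organized as follows. Theorem \ref{t:main_1} is proved in Section \ref{s:dom}. If a K\"ahler form $\alpha$ satisfies $\alpha^k=T\wedge\alpha^{k-p}$, then $T$ is bounded by a dimensional constant times $\alpha^p$. For $p=1$, this is the $J$-equation of Donaldson \cite{Donaldson} and X.X.~Chen \cite{ChenJ}. For smooth data, equations of this type were solved under numerical conditions by G.~Chen \cite{GChen} and by Fang and Ma \cite{FangMa}. We only need a weak subsolution. We get it by iterating Yau's theorem, in the manner of the Ricci iteration \cite{Rubinstein}, and taking Ces\`aro means. For $p=1$, such statements are close to the transcendental Morse inequalities, see Popovici \cite{Popovici} and the recent work of Tosatti quoted in \cite{DNN}. We claim no novelty in that case.

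Theorem \ref{t:main_2} is proved in Section \ref{s:product}. We move the currents in holomorphic families, an idea taken from \cite{DS09}. Domination implies that the product is a tame function of the parameters, so limits can be taken in any order. In Section \ref{s:holder}, we prove Theorem \ref{t:main_3} by correcting a subsolution at smaller and smaller scales. The local subsolutions are glued as in \cite{BK,CS,GChen}.

\medskip\noindent
{\bf Main notation.} Manifolds are connected. Positivity and inequalities for forms and currents are meant in the strong sense. The mass of a positive $(p,p)$-current is $\|T\|:=\langle T,\omega^{k-p}\rangle$. We fix a smooth radial function $\rho\geq0$ on $\C^k$, of integral $1$ and supported in the unit ball, and set $\rho_\epsilon(z):=\epsilon^{-2k}\rho(z/\epsilon)$. We also fix a finite cover of $X$ by balls which are relatively compact in charts. Estimates involving convolutions are understood on these balls and for small parameters. The letter $c$ denotes constants which may change from line to line.

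\section{Domination by powers of $(1,1)$-currents}\label{s:dom}

This section contains the proof of Theorem \ref{t:main_1}. Fix $1\leq p\leq k$ and set $m:=k-p$. For a positive $(p,p)$-form $\tau$ and a strictly positive $(1,1)$-form $A$, define
$$\tr_A\tau:=\frac{\tau\wedge A^m}{A^k}.$$

\begin{lemma}\label{l:linear}
Consider constant forms on $\C^k$, with $\tau\neq0$. The function $A\mapsto\tr_A\tau$ is decreasing, log-convex and homogeneous of degree $-p$. Moreover, $\tau\leq c_k(\tr_A\tau)A^p$, where $c_k$ depends only on $k$.
\end{lemma}

\begin{proof}
Homogeneity is clear. A sum of log-convex functions is log-convex. So for the other two properties, we can assume that $\tau=\bigwedge_{j\leq p}idz_j\wedge d\bar z_j$. Write $z=(z',z'')\in\C^p\times\C^m$ and view $A$ as a Hermitian form. Its Schur complement
$$A'(z'):=\min_{z''}A(z',z'')$$
is increasing and concave in $A$. The trace $\tr_A\tau$ is a constant times $\det(A|_{\C^m})/\det A=1/\det A'$. It remains to recall that $\log\det$ is increasing and concave.

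For the last assertion, choose coordinates in which $A$ is the standard form. The positive forms of trace $1$ form a compact set, and $A^p$ is interior to the positive cone.
\end{proof}

Let $T$ be a smooth $(p,p)$-form on $X$ which is strictly positive, i.e. bounded from below by a positive multiple of $\omega^p$. A positive closed $(1,1)$-current $\Theta$ is called a {\it subsolution} for $T$ if the following holds in every chart. Whenever $\tau$ is a strictly positive constant form with $\tau\leq T$ on the closed ball of center $x$ and radius $r$, the form $A:=(\Theta*\rho_r)(x)$ is strictly positive and $\tr_A\tau\leq1$.

We use Yau's theorem \cite{Yau}: a smooth volume form of the right mass is the top power of a K\"ahler form in a prescribed K\"ahler class.

\begin{proposition}\label{p:iteration}
Let $T$ be a smooth strictly positive closed $(p,p)$-form, $\alpha$ a K\"ahler form and $\nu\geq0$ a smooth $(k,k)$-form with $\int T\wedge\alpha^m+\int\nu=\int\alpha^k$. Define K\"ahler forms $\alpha_j$ in the class of $\alpha$ by
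$$\alpha_0:=\alpha\qquad\text{and}\qquad\alpha_{j+1}^k=T\wedge\alpha_j^m+\nu.$$
Then every limit value $\Theta$ of $\bar\alpha_N:=\frac1N(\alpha_0+\cdots+\alpha_{N-1})$ is a subsolution for $T$.
\end{proposition}

\begin{proof}
Since $T$ is closed, $T\wedge\alpha_j^m+\nu$ has mass $\int\alpha^k$ for every $j$. So the sequence is well-defined. We have $\tr_{\alpha_j}T\leq\alpha_{j+1}^k/\alpha_j^k$. By log-convexity,
$$\big(\tr_{\bar\alpha_N}T\big)^N\leq\prod_{j=0}^{N-1}\tr_{\alpha_j}T\leq\frac{\alpha_N^k}{\alpha^k}=:f_N.$$
The functions $f_N$ are bounded in $L^1$.

Take $\tau,x,r$ as in the definition of a subsolution and set $A_N:=(\bar\alpha_N*\rho_r)(x)$. Jensen's inequality, applied twice, gives
$$\tr_{A_N}\tau\leq\big(f_N^{1/N}*\rho_r\big)(x)\leq\big((f_N*\rho_r)(x)\big)^{1/N}\leq c^{1/N},$$
with $c$ independent of $N$. Along the chosen subsequence, $A_N$ tends to $A=(\Theta*\rho_r)(x)$. Lemma \ref{l:linear} yields $\tau\leq c_kA^p$. Since $\tau$ is strictly positive, so is $A$. We can then pass to the limit and get $\tr_A\tau\leq1$.
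\end{proof}

We next need a regularization of currents. The following one is a variant of constructions in \cite{DP,DS04}. Let $\pi_1,\pi_2$ be the projections of $X\times X$ and $\Delta$ the diagonal. Choose a smooth function $\varrho\geq0$ on $X\times X$, vanishing exactly on $\Delta$, which has the form $H_{x,y}(x-y)$ in local coordinates near $\Delta$. Here $H_{x,y}$ is a positive definite Hermitian form depending smoothly on $(x,y)$. This condition is convex and independent of the coordinates, so a partition of unity provides such a function. Set $\phi_\delta:=\log(\varrho+\delta^2)$ for $0<\delta\leq1$.

Near $\Delta$, the form $\ddc\phi_\delta$ is the pull-back of $\ddc\log(H_{x,y}(z)+|t|^2)$ by the holomorphic map $(x,y)\mapsto(x,y,[x-y:\delta])$, where $[z:t]\in\mathbb P^k$. The latter form is smooth, independent of $\delta$ and strictly positive along $\mathbb P^k$. Let $\Omega$ be a large multiple of $\pi_1^*\omega+\pi_2^*\omega$. Then $\Omega_\delta:=\Omega+\ddc\phi_\delta$ is K\"ahler. Near $\Delta$, it is comparable to $\Omega+\ddc\log(|x-y|^2+\delta^2)$, uniformly in $\delta$. In particular,
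\begin{equation}\label{e:kernel}
\Omega_\delta\leq\frac{c\,\Omega}{\varrho+\delta^2},\qquad\text{and}\qquad\delta^{-2}\ddc|x-y|^2\leq c\,\Omega_\delta\quad\text{for }|x-y|\leq\delta.
\end{equation}
For a positive closed current $T$, define $L_\delta T:=(\pi_1)_*(\Omega_\delta^k\wedge\pi_2^*T)$.

\begin{lemma}\label{l:reg}
The form $L_\delta T$ is smooth, positive and closed, and has the bi-degree of $T$. There is $c>0$, independent of $T$ and $\delta$, such that
$$\|L_\delta T\|\leq c\|T\|,\qquad\|L_\delta T\|_{\mathcal C^1}\leq c\,\delta^{-2k-1}\|T\|\qquad\text{and}\qquad T*\rho_\delta\leq c\,L_\delta T.$$
\end{lemma}

\begin{proof}
The first assertion is clear. By Stokes' theorem, the mass does not change if $\Omega_\delta$ is replaced by $\Omega$. The derivatives of order $2$ and $3$ of $\phi_\delta$ are $O(\delta^{-2})$ and $O(\delta^{-3})$, which gives the second estimate. Finally, $T*\rho_\delta$ is a constant times
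$$(\pi_1)_*\big(\rho_\delta(x-y)(\ddc|x-y|^2)^k\wedge\pi_2^*T\big).$$
So the third estimate follows from \eqref{e:kernel}.
\end{proof}

The operator $v\mapsto(\ddc v)^p$ is not continuous in $L^1$. Lower bounds by convolutions of a fixed current nevertheless pass to the limit.

\begin{lemma}\label{l:limit}
Let $T$ be a positive $(p,p)$-current on a domain of $\C^k$, with no mass on pluripolar sets. Let $v_n$ be smooth p.s.h. functions converging in $L^1_{loc}$ to a p.s.h. function $v$. Assume that $T*\rho_{1/n}\leq(\ddc v_n)^p$. Then $T\leq\langle(\ddc v)^p\rangle$.
\end{lemma}

\begin{proof}
We use two classical facts about a locally uniformly bounded sequence of p.s.h. functions $w_n$ converging in $L^1_{loc}$ to a p.s.h. function $w$.
\begin{itemize}
\item[(a)] It converges in $L^1_{loc}(\sigma)$ for every Radon measure $\sigma$ with no mass on pluripolar sets. This follows from \cite[Lemma 5.2]{Cegrell}, applied to $w_n$ and to $\max(w_n,w)$.
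\item[(b)] If $w_n\geq w-\epsilon_n$ with $\epsilon_n\to0$, then $(\ddc w_n)^p\to(\ddc w)^p$. Indeed, $(\sup_{l\geq n}w_l)^*$ decreases to $w$, so $w_n\to w$ in capacity, and Xing's theorem \cite{Xing} applies.
\end{itemize}

Fix $j$ and a compact set $K$. Let $T'$ be the restriction of $T$ to $K\cap\{v>-j\}$ and $\sigma$ its Euclidean trace measure. Set $w:=\max(v,-j)$. It is enough to prove that $T'\leq(\ddc w)^p$.

Define $v_n':=\max(v_n,-j-1)$ and $d_n:=\max(v_n',w)-v_n'\geq0$. Apply (a) to the convolutions with $\rho_{1/n}$ of the two terms of $d_n$. We find that $d_n*\rho_{1/n}$ converges in $L^1(\sigma)$ to $w-\max(v,-j-1)$, which vanishes $\sigma$-almost everywhere. Choose $0<\epsilon_n\leq1$ tending to $0$ so slowly that
$$\epsilon_n^{-1}\int d_n*\rho_{1/n}\,d\sigma\to0.$$

The set $O_n:=\{v_n>w-\epsilon_n\}$ is open, and $d_n\geq\epsilon_n$ outside it. Hence the mass of $T'*\rho_{1/n}$ outside $O_n$ tends to $0$. The function $w_n:=\max(v_n,w-\epsilon_n)$ equals $v_n$ on $O_n$. Therefore,
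$$(\ddc w_n)^p\geq\one_{O_n}\,(T'*\rho_{1/n}).$$
The right-hand side tends to $T'$. By (b), the left-hand side tends to $(\ddc w)^p$.
\end{proof}

\noindent
{\bf End of the proof of Theorem \ref{t:main_1}.}
We can assume that $\|T\|=1$. Let $T_n$ be the multiple of $L_{1/n}T+\omega^p$ of mass $\int\omega^k$. By Lemma \ref{l:reg}, $T*\rho_{1/n}\leq c\,T_n$. Proposition \ref{p:iteration}, with $\alpha=\omega$ and $\nu=0$, gives a subsolution $\omega+\ddc u_n$ for $T_n$. Normalize by $\sup u_n=0$. After extracting a subsequence, $u_n$ converges in $L^1$ to an $\omega$-p.s.h. function $u'$.

In a chart, write $\omega=\ddc\varphi$. Choose $r_n\to0$ so small that $\frac12T_n(x)\leq T_n$ on the ball of center $x$ and radius $r_n$, for all $x$. The smooth p.s.h. functions $v_n:=(\varphi+u_n)*\rho_{r_n}$ converge in $L^1_{loc}$ to $\varphi+u'$. By the definition of a subsolution and Lemma \ref{l:linear},
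$$T*\rho_{1/n}\leq c\,T_n\leq2cc_k(\ddc v_n)^p.$$

Let $E$ be a pluripolar Borel set on which the mass of $T$ is maximal. It exists because countable unions of pluripolar sets are pluripolar. Then $\one_{X\setminus E}T$ has no mass on pluripolar sets. Lemma \ref{l:limit} gives
$$\one_{X\setminus E}T\leq2cc_k\big\langle(\omega+\ddc u')^p\big\rangle.$$
By \cite{GZ05}, there is an $\omega$-p.s.h. function $u''$ equal to $-\infty$ on $E$. Set $u:=(u'+u'')/2$. Non-pluripolar products of $(1,1)$-currents are multilinear \cite{BEGZ}, so $\langle(\omega+\ddc u')^p\rangle\leq2^p\langle(\omega+\ddc u)^p\rangle$. The theorem follows.
\hfill$\square$

\section{Non-pluripolar products in arbitrary bi-degree}\label{s:product}

In this section, we first multiply cut-off currents and then remove the cut-offs. Theorem \ref{t:main_2} is proved at the end.

Tame functions form an algebra, because the square of a non-negative p.s.h. function is p.s.h. If $\xi$ is tame, then $\xi*\rho_\epsilon\to\xi$ at every point. We often use the Bedford-Taylor convergence theorem in the form of \cite[III.3.7]{Demailly12}: for a fixed positive closed current $R$, the current $v_0\,\ddc v_1\wedge\cdots\wedge\ddc v_l\wedge R$ is continuous along decreasing, locally uniformly bounded sequences of p.s.h. functions $v_0,\ldots,v_l$. In particular, let $R,R'$ be positive closed, $\xi$ tame and $w$ bounded p.s.h. Regularizing $w$, we get
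\begin{equation}\label{e:BT}
\xi R\leq R'\quad\Longrightarrow\quad\xi\,\ddc w\wedge R\leq\ddc w\wedge R'.
\end{equation}

Consider positive closed currents $T_1,\ldots,T_n,S$ near a point $x_0$, of bi-degrees $(p_i,p_i)$ and $(q,q)$. We allow the constant function $1$ among them. Set $p:=\sum p_i$ and assume that $p+q\leq k$. Let $\chi_i=\xi_i^3$ be a cut-off for $T_i$, with $\xi_iT_i\leq(\ddc v_i)^{p_i}$. Nothing is assumed on $S$.

Let $F_i(x,a)$ be holomorphic maps to $X$, defined near $(x_0,0)$ in $X\times(\C^k)^N$, with $F_i(x,0)=x$. Assume that $F:=(x,F_1,\ldots,F_n)$ is a submersion. Define
$$\bT:=F^*(S\otimes T_1\otimes\cdots\otimes T_n)\qquad\text{and}\qquad\xi:=\prod_i\xi_i\circ F_i.$$
For $\epsilon=(\epsilon_1,\ldots,\epsilon_N)$, let $\mu_\epsilon$ be the volume form in $a$ with density $\prod_l\rho_{\epsilon_l}(a_l)$. Let $Q_\epsilon$ be the direct image of $\xi^3\,\bT\wedge\mu_\epsilon$ by $(x,a)\mapsto x$. It is the average over $a$ of the product of $S$ with the pull-backs of $\chi_iT_i$ by $F_i(\cdot,a)$.

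\begin{lemma}\label{l:key}
Near $x_0$, the currents $Q_\epsilon$ converge as $\epsilon\to0$, and the limit does not depend on $\rho$. On a given test form, the convergence is uniform in the $T_i$ when the other data, including $\xi_i$ and $v_i$, are fixed.
\end{lemma}

\begin{proof}
We work on a small product $U\times A$, where $U$ is identified with the unit ball. Let $\pi$ be the projection to $A$. It suffices to treat test forms $f\gamma$, where $f$ is a real test function on $U$ and $\gamma$ is a constant positive form of bi-degree $(k-p-q,k-p-q)$. We have
$$\langle Q_\epsilon,f\gamma\rangle=\langle g,\mu_\epsilon\rangle,\qquad\text{where}\quad g:=\pi_*(f\xi^3\gamma\wedge\bT)$$
is a $(0,0)$-current on $A$. We show that $g$ is a tame function.

Write $\xi=\xi'-\xi''$ with $\xi',\xi''\geq1$ bounded p.s.h., and set $w:=\xi'^2+\xi''^2+|x|^2+|a|^2$. Suppose first that $\xi',\xi''$ are smooth. Then $\pm\ddc\xi$ and $d\xi\wedge\dc\xi$ are bounded by $\ddc w$, so $\pm\ddc(f\xi^3)\leq c\,\xi\,\ddc w$ with $c$ depending only on $f$. Regularizing $\xi',\xi''$ by convolution, we obtain in general
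$$\pm\ddc(f\xi^3\gamma\wedge\bT)\leq c\,\xi\,\ddc w\wedge\gamma\wedge\bT.$$
Tensor products and pull-backs by submersions preserve inequalities. Hence
$$\xi\bT\leq\bigwedge_i\big(\ddc(v_i\circ F_i)\big)^{p_i}\wedge S.$$
Let $W$ be a large multiple of $w+\sum v_i\circ F_i$. By \eqref{e:BT},
\begin{equation}\label{e:key}
\pm\ddc(f\xi^3\gamma\wedge\bT)\leq(\ddc W)^{k-q+1}\wedge S.
\end{equation}

Subtract a constant so that $W\leq-1$. Then replace $W$ by $\max(W,W_0)$, where $W_0:=M(|x|^2-1)$ and $M$ is large. This does not change $W$ near ${\rm supp}(f)\times A$, so \eqref{e:key} still holds. Now $W=W_0$ near $\partial U\times A$, and we can define
$$h:=\pi_*\Big((W-W_0)\sum_{l=0}^{k-q}(\ddc W)^l\wedge(\ddc W_0)^{k-q-l}\wedge S\Big).$$
Regularizing $W$ and applying the Chern-Levine-Nirenberg inequality on the fibers of $\pi$, we see that $h$ is given by a locally bounded function. The current $(\ddc W_0)^{k-q+1}\wedge S$ vanishes, since it comes from $U$. Thus
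$$\ddc h=\pi_*\big((\ddc W)^{k-q+1}\wedge S\big)\geq\pm\ddc g.$$

So $h$, $h+g$ and $h-g$ are represented by p.s.h. functions. The last two are locally bounded from above and their sum is $2h$. They are therefore locally bounded, and $g$ has a finite value $g(0)$. The sub-mean value inequality for $h\pm g$ gives
$$|\langle g,\mu_\epsilon\rangle-g(0)|\leq\langle h,\mu_\epsilon\rangle-h(0).$$
The right-hand side tends to $0$ because $h$ is p.s.h. It does not involve the $T_i$.
\end{proof}

Taking $F_i(x,a)=x-a_i$ in a chart, we can define the positive current
$$[\chi_1T_1,\ldots,\chi_nT_n;S]:=\lim_{\epsilon\to0}\ \bigwedge_i\big((\chi_iT_i)*\rho_{\epsilon_i}\big)\wedge S.$$
It is symmetric and increasing in the currents $\chi_iT_i$. Since the limit in Lemma \ref{l:key} is a joint limit, we may let some parameters tend to $0$ before the others, provided the inner limit exists. All the rules below come from this observation.

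\begin{lemma}\label{l:rules}
\begin{itemize}
\item[(1)] The current $[\chi_1T_1,\ldots,\chi_nT_n;S]$ does not depend on the coordinates.
\item[(2)] If $\chi$ is the cube of a tame function with values in $[0,1]$, then
$$[\chi\chi_1T_1,\chi_2T_2,\ldots;S]=[\chi,\chi_1T_1,\chi_2T_2,\ldots;S]=\chi\,[\chi_1T_1,\chi_2T_2,\ldots;S].$$
\item[(3)] If each $T_i$ is a product of positive closed $(1,1)$-currents with bounded potentials, then $[T_1,\ldots,T_n;S]$ is the Bedford-Taylor product $T_1\wedge\cdots\wedge T_n\wedge S$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Let $*'$ denote convolution in other coordinates. Take for $F_i$ a translation in the new coordinates followed by a translation in the old ones. Then
$$Q_{\epsilon,\epsilon'}=\bigwedge_i\Big(\big((\chi_iT_i)*\rho_{\epsilon_i}\big)*'\rho_{\epsilon_i'}\Big)\wedge S.$$
If one of $\epsilon,\epsilon'$ is fixed and the other tends to $0$, the smooth factors converge locally uniformly. The two iterated limits are the two definitions.

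(2) Add the factor $T_0=1$ with the cut-off $\chi$. The second equality follows by letting $\epsilon_0$ tend to $0$ last. For the other one, take $F_0=x-a_1-a_0$ and $F_i=x-a_i$. Then
$$Q_\epsilon=\Big(\big((\chi*\rho_{\epsilon_0})\chi_1T_1\big)*\rho_{\epsilon_1}\Big)\wedge\bigwedge_{i\geq2}\big((\chi_iT_i)*\rho_{\epsilon_i}\big)\wedge S.$$
Letting $\epsilon_0\to0$ first gives $[\chi\chi_1T_1,\ldots;S]$. If instead $\epsilon_0$ is fixed, the smooth function $\chi*\rho_{\epsilon_0}$ can be taken out of the convolution, with an error bounded by $O(\epsilon_1)\,(\chi_1T_1)*\rho_{\epsilon_1}$. So letting $\epsilon_0\to0$ last gives $\chi[\chi_1T_1,\ldots;S]$.

(3) Write $T_i=\bigwedge_l\ddc v_{il}$. Apply Lemma \ref{l:key} to the currents $\ddc v_{il}$, with the cut-off $1$ and the maps $x-a_i-a_{il}$. Then
$$Q_\epsilon=\bigwedge_i\Big(\Big(\bigwedge_l\ddc(v_{il}*\rho_{\epsilon_{il}})\Big)*\rho_{\epsilon_i}\Big)\wedge S.$$
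Letting the $\epsilon_{il}$ tend to $0$ first gives $[T_1,\ldots,T_n;S]$. Letting them tend to $0$ last gives the Bedford-Taylor product.
\end{proof}

Assume now that the currents are defined on $X$ and that $p_i\geq1$. Average the functions given by Theorem \ref{t:main_1} for the $T_i$. We get an $\omega$-p.s.h. function $u\leq-1$ such that, with $u_j:=\max(u,-j)$ and $\omega_j:=\omega+\ddc u_j$,
\begin{equation}\label{e:control}
T_i\leq c_i\,\omega_j^{p_i}\quad\text{on }\{u>-j\},\quad\text{for all }i\text{ and }j\geq1.
\end{equation}
We can take $c_i=c\|T_i\|$, with $c$ depending only on $(X,\omega)$ and $n$. Define
$$\zeta_j:=1+u_j/j\qquad\text{and}\qquad\kappa_j:=\zeta_j^3.$$
The function $\kappa_j$ is a cut-off for each $T_i$. It is positive exactly on $\{u>-j\}$, and it increases with $j$ to the characteristic function of $\{u>-\infty\}$.

We will also use the positive closed current with bounded potentials
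$$\Theta_j:=3\omega+\ddc\big(u_j+j\zeta_j^2/2\big).$$
If $u_j$ is replaced by a smooth $\omega$-p.s.h. function with values in $[-j,0]$, a direct computation gives
\begin{equation}\label{e:Theta}
\omega\leq\Theta_j,\qquad\pm\ddc\zeta_j\leq\Theta_j\qquad\text{and}\qquad j\,d\zeta_j\wedge\dc\zeta_j\leq\Theta_j.
\end{equation}
By \cite{BK}, $u_j$ is a decreasing limit of such functions. The inequalities deduced from \eqref{e:Theta} below are first obtained for these approximants. They then pass to the limit by the Bedford-Taylor theorem.

\begin{proposition}\label{p:product}
The currents $P_j:=[\kappa_jT_1,\ldots,\kappa_jT_n;S]$ increase to a positive closed current $P$ with no mass on $\{u=-\infty\}$. We have $P_j=\kappa_j^nP$ and
\begin{equation}\label{e:P-bound}
P\leq c_1\cdots c_n\,\omega_j^p\wedge S\quad\text{on }\{u>-j\}.
\end{equation}
Moreover, for all local cut-offs $\chi_i$ for $T_i$,
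\begin{equation}\label{e:P-char}
[\chi_1T_1,\ldots,\chi_nT_n;S]=\chi_1\cdots\chi_n\,P\quad\text{on }\{u>-\infty\}.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{e:control} and Lemma \ref{l:rules}, $P_j$ is a current on $X$ with $P_j\leq c_1\cdots c_n\,\kappa_j^n\,\omega_j^p\wedge S$. By the second assertion of that lemma,
$$\kappa_j^n\,[\chi_1T_1,\ldots,\chi_nT_n;S]=[\kappa_j\chi_1T_1,\ldots,\kappa_j\chi_nT_n;S]=\chi_1\cdots\chi_n\,P_j.$$
In particular, $\kappa_j^nP_l=\kappa_l^nP_j$. So we can define $P$ as $\kappa_j^{-n}P_j$ on $\{u>-j\}$ and as $0$ on $\{u=-\infty\}$. Its mass is at most $c_1\cdots c_n\|S\|$, because $\omega_j^p\wedge S$ has mass $\|S\|$. It only remains to prove that $P$ is closed, and we can assume that $p+q<k$.

Let $\ell$ be a real affine function in a chart. On currents of even degree, consider
$$DR:=\ddc(\ell R)-\ell\,\ddc R=d\ell\wedge\dc R-\dc\ell\wedge dR.$$
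This operator is a derivation, commutes with convolutions and vanishes on positive closed currents. In the smooth case, \eqref{e:Theta} gives
$$\pm D\kappa_j\leq3\zeta_j^2\big(j^{1/2}d\zeta_j\wedge\dc\zeta_j+j^{-1/2}d\ell\wedge\dc\ell\big)\leq c\,j^{-1/2}\zeta_j\Theta_j.$$
Using \eqref{e:BT} and \eqref{e:control}, we deduce that
$$\pm D(\kappa_jT_i)\leq c\,j^{-1/2}\zeta_j\Theta_j\wedge T_i\leq cc_i\,j^{-1/2}\,\Theta_j\wedge\omega_j^{p_i}.$$
Now apply $D$ to $\bigwedge_i((\kappa_jT_i)*\rho_{\epsilon_i})\wedge S$. In each term, bound the undifferentiated factors by the convolutions of $c_i\omega_j^{p_i}$. Letting $\epsilon\to0$ and using Lemma \ref{l:rules}(3), we get
$$\pm DP_j\leq c\,j^{-1/2}\,\Theta_j\wedge\omega_j^p\wedge S,$$
with $c$ independent of $j$. The mass of $\Theta_j\wedge\omega_j^p\wedge S$ is $3\|S\|$. Hence $DP=0$. By linearity in $\ell$, we have $dz_l\wedge\bar\partial P=0$ for every coordinate $z_l$. Since $p+q<k$, this implies $\bar\partial P=0$. So the real current $P$ is closed.
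\end{proof}

\begin{remark}\rm
The current $S$ is arbitrary here. Taking $n=1$ and $S=[V]$, we obtain a restriction of $T_1$ to every submanifold $V$ of dimension at least $p$ which is not contained in the pluripolar set $\{u=-\infty\}$. By \eqref{e:P-bound}, this restriction has no mass on the pluripolar subsets of $V$.
\end{remark}

\noindent
{\bf End of the proof of Theorem \ref{t:main_2}.}
Apply Proposition \ref{p:product} with $S=1$ and set $\langle T_1\wedge\cdots\wedge T_n\rangle:=P$. By \eqref{e:P-bound}, this current has no mass on pluripolar sets. The same is true of $[\chi_1T_1,\ldots,\chi_nT_n;1]$, which is locally bounded by $\bigwedge(\ddc v_i)^{p_i}$. So \eqref{e:P-char} holds everywhere. This identity characterizes $P$, since $\kappa_j\to1$ outside a pluripolar set. In particular, $P$ does not depend on $u$. For $n=2$, we obtain the existence, uniqueness, closedness and mass bound in the theorem. We now prove the four properties, with $T$ and $S$ as in its statement.

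\smallskip
(1) Commutativity is clear. Bi-additivity follows by using one function $u$ for all the currents involved. Let $R:=\langle T_1\wedge\cdots\wedge T_{n-1}\rangle$. By \eqref{e:P-bound}, $\kappa_j^{n-1}$ is a cut-off for $R$. Letting the parameter attached to $T_n$ tend to $0$ last, we find that
$$\kappa_j^n\langle R\wedge T_n\rangle=\lim_{\epsilon\to0}\kappa_j^{n-1}R\wedge\big((\kappa_jT_n)*\rho_\epsilon\big)=\kappa_j^n\langle T_1\wedge\cdots\wedge T_n\rangle.$$
The last product is symmetric, so associativity follows.

Let $f:Y\dashrightarrow X$ be dominant, and let $Y'$ be a dense Zariski open set where $f$ is a holomorphic submersion. The pull-back of $T$ to $Y'$ has finite mass. This follows from Lemma \ref{l:reg}, since the mass of $f^*(L_\delta T)$ is computed in cohomology on a resolution of the graph. By Skoda's theorem \cite{Skoda}, its extension by $0$ is closed. In suitable local coordinates on $Y'$, the map $f$ is a coordinate projection. Pull-back then commutes with convolution, provided we replace the kernel by its direct image, which is again radial. The functions $\kappa_j\circ f$ are cut-offs for $f^*T$ and $f^*S$. So $f^*\langle T\wedge S\rangle$ and $\langle f^*T\wedge f^*S\rangle$ agree on $Y'\cap\{u\circ f>-\infty\}$. Neither has mass elsewhere.

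\smallskip
(2) Choose $u$ for the two dominating currents. Then \eqref{e:control} holds for all $T_n,S_n,T,S$ with the same constants. Approximate $\kappa_j$ by continuous functions in $L^1$ of the dominating trace measures. This shows that $\kappa_jT_n\to\kappa_jT$ and $\kappa_jS_n\to\kappa_jS$. For fixed $\epsilon$, their convolutions converge locally uniformly. By the uniformity in Lemma \ref{l:key}, we get $\kappa_j^2\langle T_n\wedge S_n\rangle\to\kappa_j^2\langle T\wedge S\rangle$. By \eqref{e:P-bound}, the remainders are bounded by $c(1-\kappa_j^2)\langle(\omega+\ddc u)^{p+q}\rangle$, whose mass tends to $0$ as $j\to\infty$.

\smallskip
(3) Write locally $T_i=\ddc v_i$. The cube $\chi_i$ of $\min(1,\max(v_i+j,0))$ is a cut-off for $T_i$, and $\chi_iT_i=\chi_i\,\ddc\max(v_i,-j)$. By Lemma \ref{l:rules}, $\langle T_1\wedge\cdots\wedge T_n\rangle$ equals $\bigwedge\ddc\max(v_i,-j)$ on $\bigcap\{v_i>-j\}$. This is the definition in \cite{BEGZ}.

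\smallskip
(4) We have $T\wedge(S*\rho_\epsilon)\geq\kappa_jT\wedge((\kappa_jS)*\rho_\epsilon)$, and the right-hand side tends to $P_j=\kappa_j^2\langle T\wedge S\rangle$. The first assertion follows. The same limit is also equal to $[\kappa_j,\kappa_jS;T]$. So Lemma \ref{l:rules}(2) gives
\begin{equation}\label{e:one-sided}
P_j=\lim_{\epsilon\to0}T\wedge\big((\kappa_j^2S)*\rho_\epsilon\big).
\end{equation}

Assume now that $\mU_T$ is continuous and that $S$ has no mass on pluripolar sets. Define $\Lambda(\Psi):=\langle\Psi,\theta\rangle+\mU_T(\ddc\Psi)$. This functional equals $\langle T,\Psi\rangle$ on smooth forms. It is continuous along weakly convergent sequences of currents with $\|\ddc\Psi\|_*$ bounded. Note that an exact current $R$ with $\pm R\leq R'$, where $R'$ is positive closed, satisfies $\|R\|_*\leq2\|R'\|$.

Take a test form $\phi=f\gamma$ as in Lemma \ref{l:key}. By \eqref{e:Theta},
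$$\pm\ddc(\kappa_j^2\phi\wedge S)\leq c\|f\|_{\mathcal C^2}R_j,\qquad\text{where}\quad R_j:=\Theta_j\wedge\omega^{k-p-q}\wedge S$$
has mass $3\|S\|$. Apply this to the translates of $f$, translate back and average. With Lemma \ref{l:reg}, we see that $\Psi_\epsilon:=\phi\wedge((\kappa_j^2S)*\rho_\epsilon)$ satisfies $\pm\ddc\Psi_\epsilon\leq c\,L_\epsilon R_j$. Hence, by \eqref{e:one-sided},
$$\langle P_j,\phi\rangle=\lim_{\epsilon\to0}\Lambda(\Psi_\epsilon)=\Lambda(\kappa_j^2\phi\wedge S).$$
As $j\to\infty$, we have $\kappa_j^2S\to S$. So the last term tends to $\Lambda(\phi\wedge S)$, which is the right-hand side of \eqref{e:sp-wedge}. Thus $\langle T\wedge S\rangle=T\wedge S$. The equality $T\wedge S=T\curlywedge S$ is \cite[Th.~1.2]{DNV}.
\hfill$\square$

\section{Currents with H\"older continuous super-potentials}\label{s:holder}

We now prove Theorem \ref{t:main_3}, with the notation of Section \ref{s:dom}. We begin with some energy functionals. Let $\alpha$ be a K\"ahler form. A {\it K\"ahler potential} is a smooth function $u$ with $\alpha_u:=\alpha+\ddc u>0$. For a smooth real closed $(p,p)$-form $R$, define
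$$E_R(u):=\frac1{m+1}\sum_{l=0}^m\int u\,R\wedge\alpha_u^l\wedge\alpha^{m-l}\qquad\text{and}\qquad E(u):=\frac1{k+1}\sum_{l=0}^k\int u\,\alpha_u^l\wedge\alpha^{k-l}.$$
Their differentials at $u$ are $R\wedge\alpha_u^m$ and $\alpha_u^k$. Along a smooth path $u_t$,
\begin{equation}\label{e:second}
\frac{d^2}{dt^2}E_R(u_t)=\int R\wedge\big(\ddot u_t\,\alpha_{u_t}^m-m\,d\dot u_t\wedge\dc\dot u_t\wedge\alpha_{u_t}^{m-1}\big),
\end{equation}
and similarly for $E$. So $E$ is concave along segments of K\"ahler potentials, and so is $E_R$ if $R$ is positive. By Stokes' theorem,
\begin{equation}\label{e:exact}
E_{\ddc U}(u)=\frac1{m+1}\int U\wedge(\alpha_u^{m+1}-\alpha^{m+1}).
\end{equation}
Aubin's functionals $I(u):=\int u(\alpha^k-\alpha_u^k)$ and $J(u):=\int u\,\alpha^k-E(u)$ satisfy $0\leq I\leq(k+1)J$. We will use the following estimate for K\"ahler potentials $u,\psi$, in which $c$ depends only on $k$, see \cite[Appendix A]{BBJ}:
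\begin{equation}\label{e:BBJ}
\Big|\int u\,(\alpha_\psi^k-\alpha^k)\Big|\leq c\,I(u)^{2^{-k}}\max\big(I(u),I(\psi)\big)^{1-2^{-k}}.
\end{equation}
The next lemma adapts X.X.~Chen's convexity argument for the $J$-equation \cite{ChenJ}.

\begin{lemma}\label{l:minimum}
Let $R$ be a smooth positive closed $(p,p)$-form such that $\nu_0:=\alpha^k-R\wedge\alpha^m\geq0$. Then $E_R(u)+\int u\,\nu_0-E(u)\geq0$ for every K\"ahler potential $u$.
\end{lemma}

\begin{proof}
By \cite{Chen}, for each $\epsilon>0$ there is a smooth path of K\"ahler potentials $(u_t)_{0\leq t\leq1}$ from $0$ to $u$ such that
$$\ddot u_t\,\alpha_{u_t}^k-k\,d\dot u_t\wedge\dc\dot u_t\wedge\alpha_{u_t}^{k-1}=\epsilon\,\alpha^k.$$
This equation implies that $\ddot u_t>0$ and that $A_t:=\alpha_{u_t}-\ddot u_t^{-1}d\dot u_t\wedge\dc\dot u_t$ is positive. The integrand in \eqref{e:second} is $\ddot u_t\,R\wedge A_t^m\geq0$. So the function
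$$t\mapsto E_R(u_t)+\int u_t\,\nu_0-E(u_t)$$
has second derivative at least $-\epsilon\int\alpha^k$. It vanishes at $t=0$ together with its first derivative. It remains to let $\epsilon\to0$.
\end{proof}

Let $T$ have a H\"older continuous super-potential, with exponent $0<\beta\leq1$. Define
$$K:=2k+3,\qquad\delta_n:=\exp(-K^n)\qquad\text{and}\qquad T_n:=L_{\delta_n}T+\omega^p.$$
Note that $\delta_{n+1}=\delta_n^K$. The constants below do not depend on $n$. They remain valid when $T$ is replaced by $tT$ with $0<t\leq1$.

\begin{lemma}\label{l:scales}
We have $T_{n+1}-T_n=\ddc U_n$ for a smooth form $U_n$ such that
$$\Big|\int U_n\wedge R\Big|\leq c\,\delta_n^\beta\|R\|$$
for every smooth positive closed $(m+1,m+1)$-form $R$.
\end{lemma}

\begin{proof}
We have $\Omega_{\delta_{n+1}}^k-\Omega_{\delta_n}^k=\ddc G$, where
$$G:=(\phi_{\delta_{n+1}}-\phi_{\delta_n})\sum_{l=0}^{k-1}\Omega_{\delta_n}^l\wedge\Omega_{\delta_{n+1}}^{k-1-l}.$$
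Take $U_n:=(\pi_1)_*(G\wedge\pi_2^*T)$. We can assume that $\|R\|=1$. The integral to be estimated equals
$$\langle T,\Psi\rangle=\langle\theta,\Psi\rangle+\mU_T(\ddc\Psi),\qquad\text{where}\quad\Psi:=(\pi_2)_*(G\wedge\pi_1^*R).$$
The form $\ddc\Psi$ is a difference of two positive closed forms of bounded mass. Moreover,
$$|\phi_{\delta_{n+1}}-\phi_{\delta_n}|\leq\log(1+\delta_n^2/\varrho)\leq\delta_n\varrho^{-1/2}.$$
By \eqref{e:kernel}, the coefficients of $G$ are at most $c\,\delta_n\dist(x,y)^{1-2k}$. This singularity is integrable in $y$. Hence $\|\Psi\|_{L^1}\leq c\,\delta_n$ and $\|\ddc\Psi\|_{-2}\leq c\,\delta_n$. The H\"older continuity of $\mU_T$ gives the result.
\end{proof}

Set $\gamma:=2^{-k-2}\beta$. The following proposition is the passage from one scale to the next.

\begin{proposition}\label{p:step}
There are constants $n_0$ and $c_0$ with the following property. Let $n\geq n_0$ and let $\alpha=a\omega+\ddc w$ be a K\"ahler form with
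$$1\leq a\leq3,\qquad|w|\leq1,\qquad\Lip(w)\leq\delta_{n+1}^{-2k-2}\qquad\text{and}\qquad\tr_\alpha T_n\leq1.$$
Then there is a K\"ahler form $\alpha'=a'\omega+\ddc w'$ with
$$|a'-a|+\|w'-w\|_\infty\leq c_0\delta_n^\gamma,\qquad\Lip(w')\leq\delta_{n+2}^{-2k-2}\qquad\text{and}\qquad\tr_{\alpha'}T_{n+1}\leq1.$$
\end{proposition}

\begin{proof}
Set $\lambda:=\delta_n^{\beta/2}$, $\eta:=\delta_n^\gamma$ and $r:=\delta_{n+2}$. We take $n$ large and proceed in three steps.

\medskip\noindent
{\bf Step 1.} We construct potentials of small energy. Let $\nu:=(1+\lambda)\alpha^k-T_n\wedge\alpha^m\geq0$. Since $T_{n+1}$ is cohomologous to $T_n$, we can define K\"ahler potentials $u_j$ by
$$u_0:=0,\qquad(1+\lambda)\alpha_{u_{j+1}}^k=T_{n+1}\wedge\alpha_{u_j}^m+\nu\qquad\text{and}\qquad\int u_j\,\alpha^k=0.$$
This is the iteration of Proposition \ref{p:iteration} for $T_{n+1}/(1+\lambda)$ and $\nu/(1+\lambda)$. Consider
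$$\mJ(u):=E_{T_{n+1}}(u)+\int u\,\nu-(1+\lambda)E(u).$$
By concavity of $E_{T_{n+1}}$ and $E$,
$$\mJ(u_{j+1})-\mJ(u_j)\leq\int(u_{j+1}-u_j)\big(T_{n+1}\wedge\alpha_{u_j}^m+\nu-(1+\lambda)\alpha_{u_{j+1}}^k\big)=0.$$
So $\mJ(u_j)\leq0$ for all $j$. On the other hand, \eqref{e:exact} and Lemma \ref{l:scales} give $|E_{T_{n+1}}-E_{T_n}|\leq c\lambda^2$ on all K\"ahler potentials. Lemma \ref{l:minimum} for $R=T_n$ then gives $\mJ\geq\lambda J-c\lambda^2$. We conclude that
$$I(u_j)\leq c\lambda\quad\text{for all }j.$$

\medskip\noindent
{\bf Step 2.} We show that $|u_j*\rho_r|\leq\eta$. Fix a point $x$ in a chart and let $\mu$ be the probability measure with density $\rho_r(x-\cdot)$. Set $V:=\int\alpha^k$. By Yau's theorem, there is a K\"ahler potential $\psi$ with
$$\alpha_\psi^k=\tfrac12(\alpha^k+V\mu)\qquad\text{and}\qquad\sup\psi=0.$$
The function $\psi+w$ is $3\omega$-p.s.h. and $|w|\leq1$. By the uniform exponential integrability of normalized quasi-p.s.h. functions, see e.g. \cite{GZ05}, we have $\int e^{-\psi/c}\omega^k\leq c$. Jensen's inequality yields
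$$I(\psi)\leq\frac V2\int(-\psi)\,d\mu\leq c\log\int e^{-\psi/c}\,d\mu\leq c\log\frac1r.$$
For $u=u_j$, the left-hand side of \eqref{e:BBJ} is $\frac V2|u_j*\rho_r(x)|$. Therefore,
$$|u_j*\rho_r(x)|\leq c\,\lambda^{2^{-k}}\log\frac1r=cK^2\delta_n^{2\gamma}\log\frac1{\delta_n}\leq\eta.$$

Since $|w|\leq1$, the normalization of $u_j$ and the Chern-Levine-Nirenberg inequality give $\|u_j\|_{L^1}\leq c$. Let $u$ be a limit value in $L^1$ of the Ces\`aro means of the $u_j$. Then $\|u\|_{L^1}\leq c$ and $|u*\rho_r|\leq\eta$. By Proposition \ref{p:iteration}, $\Theta:=\alpha+\ddc u$ is a subsolution for $T_{n+1}/(1+\lambda)$.

\medskip\noindent
{\bf Step 3.} We regularize $\Theta$. On each ball $B_i$ of the cover, write $\omega=\ddc\varphi_i$ and define
$$f_i:=(a\varphi_i+w+u)*\rho_r-a\varphi_i,\qquad A_i:=a\omega+\ddc f_i=\Theta*\rho_r.$$
Since $r\Lip(w)\leq\delta_{n+1}$, we have $|f_i-w|\leq2\eta$. We also have $\Lip(f_i)\leq c\,r^{-2k-1}$. By Lemma \ref{l:reg}, the oscillation of $T_{n+1}$ on balls of radius $r$ is at most $c\,\delta_{n+1}^2$. As $T_{n+1}\geq\omega^p$, it follows that $(1-\lambda)T_{n+1}(x)\leq T_{n+1}$ on the ball of center $x$ and radius $r$. So $A_i$ is strictly positive and
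$$\tr_{A_i}T_{n+1}\leq s:=\frac{1+\lambda}{1-\lambda}.$$

Fix smooth functions $0\leq\theta_i\leq1$ with compact support in $B_i$, such that at each point of $X$ one of them equals $1$. Let $f$ be the regularized maximum, with parameter $\eta$, of the functions $f_i+10\eta\theta_i$, see \cite[I.5.18]{Demailly12}. Where $\theta_i=0$, the $i$-th function is at most $w+2\eta$, while another one is at least $w+8\eta$. So it does not contribute there, and $f$ is smooth on $X$. We have $|f-w|\leq13\eta$ and $\Lip(f)\leq c\,r^{-2k-1}$.

The regularized maximum is convex and increasing, and it commutes with adding constants. So at each point, $(a+c\eta)\omega+\ddc f$ is bounded from below by a convex combination of the $A_i$. By Lemma \ref{l:linear}, the trace of $T_{n+1}$ with respect to this K\"ahler form is at most $s$. We can take $a':=s(a+c\eta)$ and $w':=sf$.
\end{proof}

\noindent
{\bf End of the proof of Theorem \ref{t:main_3}.}
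Assume (1). Increase $n_0$ so that $c_0\sum_{n\geq n_0}\delta_n^\gamma\leq1$. Then multiply $T$ by a small constant so that $T_{n_0}\leq2\omega^p$. As noted above, this does not affect $n_0$ or $c_0$. Starting from $a_{n_0}=2$ and $w_{n_0}=0$, we can apply Proposition \ref{p:step} indefinitely. We obtain K\"ahler forms $a_n\omega+\ddc w_n$ such that $a_n$ converges to some $a\geq1$ and $w_n$ converges to a function $w$, with
$$\|w-w_n\|_\infty\leq c\,\delta_n^\gamma\qquad\text{and}\qquad\Lip(w_n)\leq\delta_{n+1}^{-2k-2}.$$
If $\delta_{n+3}<\dist(x,y)\leq\delta_{n+2}$, then
$$|w(x)-w(y)|\leq2c\,\delta_n^\gamma+\delta_{n+1}\leq(2c+1)\dist(x,y)^{\gamma/K^3}.$$
So $w$ is H\"older continuous. By Lemmas \ref{l:reg} and \ref{l:linear},
$$T*\rho_{\delta_n}\leq c\,T_n\leq cc_k\,(a_n\omega+\ddc w_n)^p.$$
The potentials converge uniformly, so we can pass to the limit. This gives (2) with $u:=w/a$.

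Clearly, (2) implies (3). Assume (3) and consider $v$ on a small ball. Subtract a constant and take the maximum with a smooth p.s.h. function, as in the proof of Lemma \ref{l:key}. This makes $v$ smooth near the boundary without changing it on a smaller ball. Multiplying by a test function, we extend it to a H\"older continuous quasi-p.s.h. function on $X$. A small multiple of a finite sum of such functions satisfies (2).

Finally, assume (2). The current $\omega+\ddc u$ has a H\"older continuous super-potential, and this property is stable under wedge-products, see \cite{DS10,DN14}. The domination principle \cite[Th.~1.1]{DNV}, recalled in the introduction, then gives (1).
\hfill$\square$

\end{document}
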